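\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\Q{\mathbf{Q}}\def\Z{\mathbf{Z}}\def\F{\mathbf{F}}\def\A{\mathbf{A}}
\def\Qbar{\overline{\Q}}\def\OL{\mathcal{O}}\def\eps{\epsilon}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\PGL{\mathrm{PGL}}
\def\ad{\mathrm{ad}}\def\Tr{\mathrm{Tr}}\def\Sym{\mathrm{Sym}}
\def\Gal{\mathrm{Gal}}\def\HT{\mathrm{HT}}\def\End{\mathrm{End}}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cE{\mathcal{E}}\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}\def\cK{\mathcal{K}}\def\cX{\mathcal{X}}
\def\n{\mathfrak{n}}\def\m{\mathfrak{m}}\def\g{\mathfrak{g}}
\def\Hy{\mathbf{H}}\def\T{\mathbf{T}}\def\BdR{B^{+}_{\mathrm{dR}}}
\def\Remark{\medskip\noindent{\bf Remark.}\ }
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}

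\begin{document}
\title{Even Galois Representations and Hodge Symmetry in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a strongly irreducible regular geometric Galois representation of a totally real or CM field has symmetric Hodge--Tate weights and is odd at every real place, provided that its weights satisfy a spacing condition (for example, that they are all even). The dimension, the prime $p$ and the residual representation are arbitrary, and neither self-duality nor ordinarity is assumed. In dimension two, over a totally real or imaginary quadratic field, we need only irreducibility and regularity.
\end{abstract}
\maketitle

\section{Introduction}

A Galois representation which comes from a motive is accompanied by a Hodge structure, and so it obeys constraints at the infinite places. In this paper we deduce these constraints from the de Rham condition at $p$.

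Let $E$ be a totally real or CM field with complex conjugation $c$, and let
$$\rho:G_E\to\GL_n(\Qbar_p)$$
be \emph{geometric}: continuous, unramified almost everywhere, and de Rham above $p$. Write $\HT_\tau$ for its Hodge--Tate weights at $\tau:E\to\Qbar_p$; the cyclotomic character $\eps$ has weight $1$. We call $\rho$ \emph{regular} if each $\HT_\tau$ has $n$ distinct elements, and \emph{strongly irreducible} if it is irreducible on every open subgroup. The conjectures of Fontaine and Mazur~\cite{FM} predict the following.

\begin{conj}\label{conj}
Let $\rho$ be irreducible, regular and geometric.
\begin{enumerate}
\item $\rho$ is \emph{symmetric}: there is an integer $w$ with $\HT_{\tau c}=w-\HT_\tau$ for all $\tau$.
\item If $E$ is totally real, $\rho$ is \emph{odd}: $\Tr\,\rho(c_v)\in\{-1,0,1\}$ for every complex conjugation $c_v\in G_E$.
\end{enumerate}
\end{conj}

For $n=2$, Calegari~\cite{C1} proved~(2) when $p>7$, $\rho$ is ordinary, the residual image contains $\SL_2(\F_p)$, and $[E(\zeta_p)^+:E]>2$. In~\cite{C2} he removed ordinarity when $p>7$ splits completely in $E$, under global and local conditions on the residual representation; see~\cite{TB} for work on the residually reducible case. In higher dimension the conjecture has been approached through potential automorphy, by way of~\cite{Clo,CL}. The theorems of~\cite{BLGGT,Qian} which supply this need a large residual image, and either self-duality or ordinarity.

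We say that $\rho$ is \emph{spaced} if the set
$$\bigcup_\tau\,\{a+b: a\in\HT_\tau,\ b\in\HT_{\tau c}\}$$
does not contain two consecutive integers. This holds, for instance, if all the weights are even.

\begin{theorem}\label{even}
Let $E$ be totally real, let $p$ be any prime, and let $\rho:G_E\to\GL_n(\Qbar_p)$ be irreducible, regular and geometric. Suppose that one of the following holds.
\begin{enumerate}
\item $n=2$.
\item $\rho$ is strongly irreducible and takes values in the orthogonal group.
\item $\rho$ is strongly irreducible and spaced.
\end{enumerate}
Then $\rho$ is odd.
\end{theorem}

Case~(1) is the main theorem of~\cite{C1} with all four of the above hypotheses removed. The odd case of the Fontaine--Mazur conjecture (see~\cite{Pan}, and~\cite[\S1]{T2} for $p=3$) now gives:

\begin{corr}
If $p$ is odd, every irreducible regular geometric $\rho:G_\Q\to\GL_2(\Qbar_p)$ is modular up to twist.
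\end{corr}

Calegari also proved Conjecture~\ref{conj}(1) for two-dimensional ordinary representations of an imaginary quadratic field in which $p>7$ splits, again with large residual image~\cite{C1}. Our second theorem extends this.

\begin{theorem}\label{parallel}
Let $E$ be totally real or CM, let $p$ be any prime, and let $\rho:G_E\to\GL_n(\Qbar_p)$ be irreducible, regular and geometric. Suppose that one of the following holds.
\begin{enumerate}
\item $n=2$ and $E$ is imaginary quadratic.
\item $\rho$ is strongly irreducible and spaced.
\end{enumerate}
Then $\rho$ is symmetric.
\end{theorem}

We do not obtain all of Conjecture~\ref{conj}; section~\ref{comp} says what is missing.

\medskip

The idea is a converse to Ribet's lemma. A spaced counterexample has a twist $V$ for which an Euler characteristic produces extensions of $V$ by its conjugate dual $V^{c\vee}$ and also of $V^{c\vee}$ by $V$. With both extensions in hand, we can deform $V\oplus V^{c\vee}$ to irreducible representations after allowing ramification at Taylor--Wiles primes. We steer this deformation to an automorphic point, and analytic continuation shows that $V\oplus V^{c\vee}$ comes from a definite unitary group, which is impossible. (In fact we first tensor with an auxiliary representation.) In the self-dual cases, the same deformation argument applies to the representations $\ad^0\rho$ and $\rho\otimes\rho^c$ used in~\cite{C1}.

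Several ingredients have precedents. Tensoring with an auxiliary representation is Harris's trick, as used in~\cite{C2,BLGGT}. Taylor--Wiles arguments up to bounded torsion occur in~\cite{Pan,NT}, and the degeneration of the Iwahori Hecke algebra at $q=1$ is used in~\cite{CHT,NT}. Thorne~\cite{T2} removed residual hypotheses, for odd ordinary potentially crystalline representations of weight two, by combining Hensel's lemma with bounds that are uniform in the base field. Section~\ref{global} uses this principle in a family. We also use generalized matrix algebras as in~\cite{BC}, and patching by ultrafilters as in~\cite{Sch}.

Section~\ref{tensor} proves Theorem~\ref{parallel} and section~\ref{evensec} proves Theorem~\ref{even}. Both rest on a local and a global theorem, which are proved in sections~\ref{local} and~\ref{global}. RACSDC stands for regular algebraic, conjugate self-dual, cuspidal.

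\section{The Tensor Representation}\label{tensor}

Let $F$ be totally real, let $K/F$ be a CM quadratic extension with character $\delta$, and put $K_\infty=K(\zeta_{p^\infty})$. An \emph{extension} means a finite totally real extension $F'/F$, with $K$ replaced by $K'=KF'$.

Let $\cG_n=\GL_n\rtimes\{1,j\}$, where $jgj={}^tg^{-1}$. A \emph{unitary representation} is a continuous $r:G_F\to\cG_n(\Qbar_p)$ with $r^{-1}(\GL_n)=G_K$. Equivalently, it is a representation of $G_K$ with a nondegenerate symmetric pairing such that $\langle gx,cgc\,y\rangle=\langle x,y\rangle$. Words such as ``regular'' and ``irreducible'' refer to $r|_{G_K}$. Tensor products of unitary representations are unitary. We write $\ad\,r$ for the action of $G_F$ on $M_n=\mathrm{Lie}\,\cG_n$.

Any representation $V$ of $G_K$ gives a unitary representation $\Hy(V)=V\oplus V^{c\vee}$. The two off-diagonal blocks $\n^+$ and $\n^-$ are mutually dual summands of $\ad\,\Hy(V)$. We have $\n^+|_{G_K}=V\otimes V^c$, and each complex conjugation acts on $\n^+$, in a suitable basis, by $X\mapsto-{}^tX$.

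For a geometric representation $U$ of $G_F$, put
$$\chi(U)=\sum_{\tau:F\to\Qbar_p}\#\{a\in\HT_\tau(U):a>0\}-\sum_{v|\infty}\dim U^{c_v},$$
counting weights with multiplicity. The Greenberg--Wiles formula gives
\begin{equation}\label{GW}
\dim H^1_f(F,U)\ge\chi(U)\qquad\text{if }H^0(F,U^\vee(1))=0.
\end{equation}
Call a representation \emph{positive} if it has a direct summand $U$ with $\chi(U)>0$. This property persists in extensions. Both main theorems follow from the next one.

\begin{theorem}\label{key}
Let $r$ be a regular geometric unitary representation of dimension at least $2$.
\begin{enumerate}
\item If $r$ is strongly irreducible, then $\ad\,r$ is not positive.
\item If $r=\Hy(V)$ with $V$ strongly irreducible, then $\n^+$ and $\n^-$ are not both positive.
\end{enumerate}
\end{theorem}

\subsection{A digression about automorphic forms}
Fix $\iota:\Qbar_p\simeq\mathbf{C}$ and an algebraic character $\psi$ of $G_K$ with $\psi\psi^c=\eps$ \cite[Lemma~A.2.5]{BLGGT}. A representation is \emph{automorphic} if on $G_K$ it equals $r_\iota(\pi)\otimes\psi^{n-1}$ for a RACSDC representation $\pi$ of $\GL_n(\A_K)$. It is \emph{compatible} if it belongs to a pure regular weakly compatible system of unitary representations. We use the following known results.

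\begin{itemize}
\item[(A1)] Automorphic representations are compatible. The $\pi_v$ are tempered, and local-global compatibility, including monodromy, holds at all finite places \cite[Theorem~2.1.1]{BLGGT}, \cite{Car}.
\item[(A2)] Suppose that $K/F$ is unramified at finite places and $4\mid[F:\Q]$. Let $G/F$ be the unitary group of rank $n$ which is compact at infinity and quasi-split elsewhere. Every RACSDC $\pi$ descends to $G$. Every automorphic representation $\Pi$ of $G$ has a base change which is an isobaric sum of conjugate self-dual discrete representations, compatibly with local base change at split and unramified places \cite[5.3, 5.4]{Lab}. So $\Pi$ has a Galois representation $R_\Pi\simeq R_\Pi^{c\vee}$, which is a direct sum of automorphic representations twisted by powers of $\psi$.
\item[(A3)] Finitely many compatible representations become direct sums of automorphic ones over a common extension, which can be chosen linearly disjoint from any given finite extension \cite[Theorem~2.1]{PT}.
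\item[(A4)] If $R$ is automorphic and irreducible on $G_{K_\infty}$, then $H^1_f(F,\ad\,R)=0$ \cite{T1}, extending~\cite{NT}. By temperedness, this group contains every finitely ramified class which is de Rham above $p$.
\item[(A5)] Let $T/F$ be a smooth geometrically connected variety with a point at each real place. Let $\pi_1(T)\to H$ be a surjection onto a topologically finitely generated, virtually pro-$p$ group. Then $T$ has a point over an extension $F'$, linearly disjoint from any given finite extension, such that $G_{F'}\to H$ is surjective.
\end{itemize}
Statement (A5) is a form of Moret-Bailly's theorem \cite[Proposition~3.1.1]{BLGGT}. The Frattini subgroup of $H$ is open, so one may take $H$ finite. One then imposes a local condition for each conjugacy class of $H$, using Chebotarev's theorem and Hensel's lemma.

\subsection{Linked representations}
Let $\cK$ be a finite extension of $\Q_\ell$ and $N$ a nilpotent conjugacy class. Consider the rigid space of lifts of the trivial representation $G_\cK\to\GL_n(\F_p)$ which are unipotently ramified if $\ell\ne p$, and semistable of given weights if $\ell=p$~\cite{Kis}. Let $\cX_N$ be the locally closed subspace on which the monodromy operator lies in $N$.

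The map sending a lift to its Frobenius, monodromy and (if $\ell=p$) Hodge filtration is formally smooth; for $\ell=p$ see \cite[Proposition~3.3.1]{Kis}. For a fixed monodromy operator, the possible Frobenii form a torsor under its centralizer. Hence $\cX_N$ is smooth. Its tangent space at $R$ contains all cocycles with class in $H^1_f(\cK,\ad\,R)$, since these do not deform the monodromy.

Two representations of $G_\cK$ are \emph{linked} if, after a finite extension of $\cK$, they lie on the same connected component of some $\cX_N$. This is an equivalence relation, a variant of ``connects'' in~\cite{BLGGT}. A continuous family over a connected reduced affinoid is trivial modulo $p$ on an open subgroup. So it links its members, provided that they have the required type. In particular, conjugate representations are linked, and so are unramified twists.

For $\ell=p$, call a de Rham representation \emph{deep} if its Newton polygon lies at least $1$ above its Hodge polygon at each of $1,\dots,n-1$. Here slopes are those of the absolute Frobenius with $v(p)=1$, and the Hodge polygon is averaged over the embeddings of $\cK$.

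\begin{theorem}\label{locthm}
Let $\rho_0,\rho_1:G_\cK\to\GL_n(\Qbar_p)$ have conjugate monodromy operators. If $\ell=p$, suppose that both are de Rham and deep, with the same regular weights. Then they are linked.
\end{theorem}

\begin{theorem}\label{globthm}
Let $R_0$ and $R_1$ be regular geometric unitary representations. Suppose that:
\begin{enumerate}
\item $R_0$ is compatible and irreducible on $G_{K_\infty}$, and $R_0(\gamma)$ has distinct eigenvalues for a dense set of $\gamma\in G_{K_\infty}$.
\item $R_0$ and $R_1$ have the same semisimplified reduction on $G_K$, and are linked at some place of $K$ above each finite place of $F$.
\item Either {\rm(a)} $R_1$ is irreducible on $G_{K_\infty}$, or {\rm(b)} $R_1=\Hy(V)$, where $V$ and $V^{c\vee}$ are irreducible and non-isomorphic on $G_{K_\infty}$, and both groups $H^1_f(F,\n^\pm)$ are nonzero.
\end{enumerate}
Then $R_1|_{G_{K'}}\simeq R_\Pi$ for some $\Pi$ as in {\rm(A2)}, over an extension $F'$ which can be chosen linearly disjoint from any given finite extension.
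\end{theorem}

\subsection{Two auxiliary representations}
Let $r$ be as in Theorem~\ref{key}, of dimension $n$. After an extension, we may assume that $\zeta_p\in K$ and that (A2) applies. We may also assume that the places above $p$, and those where $r$ or $\psi$ ramifies, form a set $S$ of places $v=\tilde v\tilde v^c$ which split in $K$.

An irreducible representation of $\GL_n(F_v)$ which contains an affine generic character of the pro-unipotent Iwahori subgroup is supercuspidal \cite[\S9]{GR}. We call such a character a \emph{simple type}.

\begin{lemma}\label{model}
There is an automorphic $s$ with the same Hodge--Tate weights as $r$ and the same monodromy class at every finite place, such that the Zariski closure of $s(G_K)$ contains $\SL_n$.
\end{lemma}

\begin{proof}
Add to $S$ a split place $v_0$ of large residue characteristic, and impose a simple type there. Then all arithmetic stabilizers in $G(F)$ are trivial and all base changes are cuspidal.

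Let $K^\dagger$ be the compositum of the extensions of $K$ of degree at most $n$ which are unramified outside $S$. Choose a large prime $l\equiv1\bmod n$. Following~\cite{KLS}, choose a split place $v_1$ which splits completely in $K^\dagger$ and whose norm has order $n$ modulo $l$. Impose at $v_1$ a depth zero supercuspidal type for which inertia has image of order $l$. At a split place $v_2$ of norm $1\bmod l$, impose the principal series type for which inertia is generated by $\mathrm{diag}(\zeta_l,1,\dots,1)$.

Now let $v\in S$, $v\ne v_0$. Suppose that $\pi_v$ is tempered and Iwahori-spherical, with monodromy given by a partition $P$. Its Iwahori invariants form the module over the finite Hecke algebra which corresponds to $\mathrm{Ind}_{S_P}^{S_n}\mathrm{sgn}$. These induced representations are a basis of the representation ring of $S_n$. So there is a virtual representation $\theta_v$ of $\GL_n(\OL_{F_v})$ whose multiplicity in a tempered $\pi_v$ is $1$ if $\pi_v$ is Iwahori-spherical with the monodromy of $r$, and is $0$ otherwise. By the Plancherel formula, $\dim\theta_v>0$.

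Take forms on $G$ of the required weight, with the simple type at $v_0$ and hyperspecial level outside $S\cup\{v_1,v_2\}$. Under the product of the maximal compact subgroups at the remaining places, they form a nonzero multiple of the regular representation. So the product of our types has positive multiplicity, and this gives $s$.

If $s$ were induced from a proper extension of $K$, that extension would be unramified at $v_1$ and $v_2$, since $l>n$. It would lie in $K^\dagger$, contradicting irreducibility at $v_1$. By Clifford theory and regularity, $s$ is therefore strongly irreducible. Its derived Lie algebra is normalized by a pseudo-reflection of determinant $\ne\pm1$, so it equals $\mathfrak{sl}_n$ \cite[Theorem~1.4]{Katz}.
\end{proof}

\begin{lemma}\label{seed}
After an extension, there is an integer $m\ge2$ prime to $p$ with the following property. For any distinct integers $\beta_1,\dots,\beta_m$ there is an automorphic $b$ such that:
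\begin{enumerate}
\item at each $\tilde v|p$, its Weil--Deligne representation is irreducible and its weights at every embedding are the $\beta_i$;
\item $r\otimes b$ and $s\otimes b$ have the same semisimplified reduction on $G_K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma$ be the Galois group over $F$ of a finite Galois extension which contains $K$ and trivializes $\bar r$ and $\bar s$. Let $\Gamma_K$ be the image of $G_K$, and let $P$ be a Sylow $p$-subgroup of $\Gamma$. Suppose that the Brauer character of a representation $X$ of $\Gamma$ vanishes on the nontrivial $p$-regular elements of $\Gamma_K$. Then $\bar r\otimes X$ and $\bar s\otimes X$ have the same semisimplification on $G_K$. We first find an automorphic $b_0$, of dimension $m$ prime to $p$, whose reduction is the tensor product of such an $X$ with another representation.

\emph{Suppose that $p$ is odd.} Take $X=\F_p[\Gamma/P]\oplus\F_p[\Gamma/\langle c\rangle]^{\oplus p}$ and $m=2\dim X$. Let $\eta$ be a character of $G_F$ of prime order not dividing $p|\Gamma|$. Then $X\otimes(\eta\oplus\eta^{-1}\bar\eps^{\,1-m})$ is symplectic with multiplier $\bar\eps^{\,1-m}$. By \cite[Theorem~3.1.2]{BLGGT}, any such representation is the reduction of a regular algebraic polarized cuspidal representation, over an extension linearly disjoint from a given field. The Brauer character is nonzero at $p$-regular elements which lie above $c$ and have $\eta\ne1$. So the representation differs from its twist by $\delta$, and its base change to $K$ is cuspidal. A twist of the base change is RACSDC \cite[Lemma~4.1.4]{CHT}, and gives $b_0$.

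\emph{Suppose that $p=2$.} Take $X=\F_2[\Gamma/P]^{\oplus7}$ and $m=\dim X$. Choose a prime $f>100m+100$ and a prime $N\mid2^f-1$. Every prime factor of $2^f-1$ is $1\bmod f$, so $2^f-1$ is prime to $m$. We may assume that $\zeta_N\in K$. Let $\lambda|2$ be a prime of $\Q(\zeta_N)$; its residue field is $k=\F_{2^f}$.

Consider the Dwork family $\sum x_i^N=Nt\prod x_i$ over $T=\A^1\setminus\mu_N$. Qian \cite[\S3]{Qian} finds in its middle cohomology an eigenspace $\mathcal V$ for the diagonal symmetries, of rank $m$, with distinct Hodge--Tate weights and regular unipotent monodromy at infinity. As $2$ has odd order modulo $N$, its geometric monodromy group modulo $\lambda$ is $\SL_m(k)$ (\emph{loc.\ cit.}). Complex conjugation takes $\mathcal V$ to its Poincar\'e dual. So the fibres at totally real points, twisted by $\psi^{N-2}$, give compatible representations, and the reduction of $\mathcal V$ extends to $\pi_1(T_F)\to\cG_m(k)$.

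The determinant of this last map is a homomorphism $G_F\to\cG_1(k)$, and it has an $m$th root $\eta$. Regard the orthogonal representation $X$ as unitary. The isomorphisms of determinant one between $X\otimes\eta$ and $\mathcal V\bmod\lambda$ form a geometrically connected cover $T'$ of $T_F$. It has points at all real places, because two invertible symmetric matrices over $k$ of the same odd size and the same determinant are $\SL_m(k)$-congruent. The $\lambda$-adic geometric monodromy over $T'$ is semisimple and contains a regular unipotent element, so it is irreducible. By (A5), some fibre at a totally real point of $T'$ is irreducible. By (A3), it gives $b_0$.

\emph{Changing weight and type.} Descend $b_0$ to $G$, and fix a sufficiently small level away from $p$. The mod $p$ eigensystem of $b_0$ occurs, with trivial coefficients, at some level at $p$. A pro-$p$ group has invariants in every nonzero smooth mod $p$ representation. So the eigensystem occurs at the pro-$p$ Iwahori level $U_p$. Take as coefficients a lattice in the algebraic representation of the desired weight, twisted by a simple type at each $v|p$. Its reduction is an iterated extension of trivial representations of $U_p$. Spaces of automorphic forms are exact in the coefficients, so the eigensystem occurs with these coefficients too. This gives $b$.
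\end{proof}

\subsection{The proof of Theorem~\ref{key}}
Choose $s$ and $b$ as above, with $\beta_i=B(m+1)^i$ for a large integer $B$. Put $R_0=s\otimes b$. It is regular, hence compatible. Lemma~\ref{big} shows that $R_0$ satisfies condition~(1) of Theorem~\ref{globthm}. It also shows that $r\otimes b$ in case~(1), and $W=V\otimes b$ in case~(2), is irreducible on $G_{K_\infty}$.

At $\tilde v|p$, all slopes of $b$ are equal. So the distance between the Newton and Hodge polygons of $r\otimes b$, or of $s\otimes b$, is at least $B/2-O(1)$ at each interior integer. Both representations are therefore deep. By Theorem~\ref{locthm} and Lemma~\ref{seed}, the pair $(R_0,r\otimes b)$ satisfies condition~(2).

\emph{Case (1).} By Theorem~\ref{globthm}, $r\otimes b$ is automorphic over some $F'$, which we may choose so that it stays irreducible on $G_{K'_\infty}$. Since $\ad\,r$ is a summand of $\ad(r\otimes b)$, (A4) gives $H^1_f(F',\ad\,r)=0$. Also $r\not\simeq r(1)$. So (\ref{GW}) shows that $\ad\,r$ is not positive.

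\emph{Case (2).} Suppose that $U^\pm\subset\n^\pm$ are summands with $\chi(U^\pm)>0$. Let $D=\dim W$. Choose a character $\eta$ of $G_F$ of $p$-power order such that $\eta^{4D}$ ramifies at a place prime to $p$ above which $V$ and $b$ are unramified. For $i=1,2$, put
$$R_i=\Hy(W\eta^i)=W\eta^i\oplus W^{c\vee}\eta^{-i}.$$
This has the same reduction as $r\otimes b=\Hy(W)$, and agrees with it on an open subgroup. Its two summands have different determinants on $G_{K_\infty}$. Its off-diagonal blocks have summands $U^\pm\otimes\eta^{\pm2i}$, whose Selmer groups are nonzero by~(\ref{GW}). So Theorem~\ref{globthm} applies to $R_i$.

Neither summand of $R_i$ is a twist of an automorphic representation by a power of $\psi$, since such a twist is conjugate self-dual on $G_{K_\infty}$. By (A2), $R_i$ is therefore attached to a \emph{cuspidal} representation over some extension. Apply this to $R_1$, then to $R_2$ over the resulting field, and then apply (A3) to both. At each step, use linear disjointness to preserve the images of all representations involved. We obtain a single $K'$ over which $R_1$ and $R_2$ come from cuspidal representations $\pi_1$ and $\pi_2$.

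The sum of the twists of $R_i$ by all powers of $\eta$ does not depend on $i$. By strong multiplicity one for isobaric sums~\cite{JS}, $R_2\simeq R_1\otimes\eta^k$ on $G_{K'}$ for some $k$. The weights of $W$ and $W^{c\vee}$ are disjoint, so
$$W\eta^2\simeq W\eta^{1+k},\qquad W^{c\vee}\eta^{-2}\simeq W^{c\vee}\eta^{k-1}.$$
Taking determinants gives $\eta^{2D}=1$ on $G_{K'}$, a contradiction. \qed

\subsection{The proof of Theorem~\ref{parallel}}\label{parproof}
\emph{Case (2).} Take $K=E$ if $E$ is imaginary, and otherwise take $F=E$ and any $K$. Let $d=[F:\Q]$. Let $\Sigma$ be the multiset of the $dn^2$ sums $a+b$ with $a\in\HT_\tau$ and $b\in\HT_{\tau c}$, where $\tau$ runs over the embeddings of $K$ modulo $c$. For an integer $k\notin\Sigma$, put $V=\rho|_{G_K}\otimes\psi^{-k}$. Then $\Hy(V)$ is regular, and
\begin{equation}\label{count}
\chi(\n^\pm)=\#\{x\in\Sigma:\pm(x-k)>0\}-\tfrac12dn(n-1).
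\end{equation}
Delete from $\Sigma$ its $dn(n-1)/2$ largest and its $dn(n-1)/2$ smallest elements, leaving $dn$ elements. If these are not all equal, then, as $\rho$ is spaced, some $k\notin\Sigma$ lies strictly between two of them. Both numbers in~(\ref{count}) are then positive, contradicting Theorem~\ref{key}(2). So some $w$ occurs at least $dn$ times in $\Sigma$. Each $\tau$ contributes at most $n$ copies of $w$, with equality only if $\HT_{\tau c}=w-\HT_\tau$.

\emph{The dihedral case.} Suppose that $n=2$ and that $\rho$ is not strongly irreducible, with $E$ totally real or CM. By regularity, $\rho$ is induced from an algebraic character of a quadratic extension $M/E$, whose weights differ at the two embeddings above each $\tau$. The weights of an algebraic character are constant if $M$ has no imaginary CM subfield. Otherwise they factor through the maximal CM subfield, and weights at conjugate embeddings have constant sum. So $M$ is an imaginary CM field, and $\rho$ satisfies Conjecture~\ref{conj}.

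\emph{Case (1).} We may now assume that $\rho$ is strongly irreducible. Take $K=E$, and suppose that the gaps $h,h'$ between the weights at the two embeddings are different. Then $r=\rho\otimes\rho^{c\vee}$ is regular. It is strongly irreducible by Goursat's lemma, since $\ad^0\rho$ and $\ad^0\rho^c$ have different weights. It is unitary for the form $\Tr(XY)$ on $M_2$.

On the summand $U=\ad^0\rho\otimes\ad^0\rho^c$ of $\ad\,r$, complex conjugation acts as minus the interchange of the factors, so $\dim U^c=3$. The weights of $U$ are $ih+jh'$ with $i,j\in\{-1,0,1\}$, and four of them are positive. So $\chi(U)=1$, contradicting Theorem~\ref{key}(1). \qed

\section{Even Representations}\label{evensec}

We prove Theorem~\ref{even}. Take $F=E$ and any $K$. Let $n_v^\pm$ be the multiplicities of $\pm1$ in $\rho(c_v)$, and put
$$\Delta=\sum_{v|\infty}\left(\lfloor n^2/4\rfloor-n_v^+n_v^-\right).$$
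Each term is nonnegative, and $\rho$ is odd exactly when $\Delta=0$. The $c_v$-invariants of $\Sym^2\rho\otimes\delta$ have dimension $n_v^+n_v^-$. If $a_1<\dots<a_n$ and $a_i+a_{n+1-i}=w$ for all $i$, then exactly $\lfloor n^2/4\rfloor$ pairs $i\le j$ have $a_i+a_j>w$.

\emph{Case (2).} The orthogonal form makes $\rho$ into a unitary representation $r$, with $\ad\,r=\wedge^2\rho\oplus(\Sym^2\rho\otimes\delta)$. The weights are symmetric about $0$, so $\chi(\Sym^2\rho\otimes\delta)=\Delta$. By Theorem~\ref{key}(1), $\Delta=0$.

\emph{Case (1).} The dihedral case was treated in section~\ref{parproof}. Otherwise case~(2) applies to $\ad^0\rho$. Thus $\ad^0\rho(c_v)\ne1$, and so $\rho(c_v)$ has trace zero.

\emph{Case (3).} By Theorem~\ref{parallel}, $\rho$ is symmetric for some $w$. As $\rho$ is spaced, $k=w+1$ is not in $\Sigma$. Put $V=\rho|_{G_K}\otimes\psi^{-k}$. By~(\ref{count}), $\chi(\n^-)=dn>0$. The transfer of $\psi$ to $G_F$ is the totally even character $\eps\delta$, so
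$$\n^+=\left(\wedge^2\rho\oplus(\Sym^2\rho\otimes\delta)\right)\otimes(\eps\delta)^{-k}.$$
A sum of two weights exceeds $k$ exactly when it exceeds $w$. So the second summand has $\chi=\Delta$. By Theorem~\ref{key}(2), $\Delta=0$. \qed

\section{Local Families}\label{local}

We prove Theorem~\ref{locthm}. Suppose first that $\ell\ne p$. After conjugation and an extension of $\cK$, the two representations are unipotent and equal on inertia, and are trivial modulo $p$. Interpolating linearly between the two images of Frobenius links them.

Now let $\ell=p$. We may assume that the $\rho_i$ are semistable with weights in $[0,h]$. Call a semistable representation \emph{generic} if no ratio of two Frobenius eigenvalues is a root of unity, and each Hodge flag is transverse to every sum of eigenlines. By formal smoothness, we may move the $\rho_i$ slightly in $\cX_N$ so that they are generic. This does not change their slopes.

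\subsection{Period matrices}
Let $L$ be a coefficient field containing the conjugates of $\cK$ and the Frobenius eigenvalues, of degree $e>nh$ over $\Q_p$. Write $\OL$, $\varpi$ and $\F_q$ for its ring of integers, a uniformizer and its residue field. Then enlarge $\cK$ to contain the conjugates of $L$. For $\sigma:L\to\overline\cK$, let $\mu_\sigma=(\mu_{\sigma,1}<\dots<\mu_{\sigma,n})$ be the weights, and put $d_i=\sum_\sigma\mu_{\sigma,i}$.

Let $C$ be the completion of $\overline\cK$, and let $A_{\inf}=W(\OL_{C^\flat})\otimes_{W(\F_q)}\OL$. Let $B\supset A_{\inf}$ be the Fr\'echet algebra of Fargues and Fontaine, $\varphi$ its $q$-Frobenius, and $X$ their algebraic curve over $L$. We use the following facts from~\cite{FF}.

The element $t$ vanishes simply at $e$ points $y_\sigma$ of $X$, and completion gives $\sigma$-linear maps $\iota_\sigma:B\to\BdR$. The complement of these points is the spectrum of $B_e=B[1/t]^{\varphi=1}$, and
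\begin{equation}\label{fund}
0\to L\to B_e\to\textstyle\prod_\sigma B_{\mathrm{dR}}/\BdR\to0
\end{equation}
is exact. When the order of the poles is bounded, (\ref{fund}) is a split sequence of $L$-Banach spaces. Bundles with nonnegative slopes have no $H^1$. The residue field $C_y$ at any closed point $y$ is an untilt of $C^\flat$, so it has the same value group and residue field as $\overline L$.

Let $B_{\log}=B[\log[p^\flat]]$, and let $\partial$ be differentiation with respect to $\log[p^\flat]$. A subscript $\cA$ denotes completed tensor product with a reduced $L$-affinoid algebra $\cA$, taken before $t$ is inverted. This operation is exact, since $\cA$ has an orthonormal basis.

Let $\Phi\in\GL_n(\cA)$ satisfy $\Phi N=qN\Phi$, where $N$ now denotes a nilpotent matrix. A \emph{frame} for $(\Phi,N)$ is a matrix $S$ over $B_{\log,\cA}$, invertible once $t$ is inverted, such that
$$\varphi S=\Phi S,\qquad\partial S=NS,\qquad\iota_\sigma(S)\in g_\sigma t^{\mu_\sigma}\GL_n(B^+_{\mathrm{dR},\cA})$$
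for some $g_\sigma\in\GL_n(B^+_{\mathrm{dR},\cA})$. The period matrix of $\rho_i$ is a frame over $L$. Its $g_\sigma$ lie in $\GL_n(\overline\cK)$ and describe the Hodge flags. Depth says that
\begin{equation}\label{deep}
d_1+\dots+d_i+e\le v_L(\alpha)\le d_{n-i+1}+\dots+d_n-e
\end{equation}
whenever $\alpha$ is a product of $i$ of the eigenvalues of $\Phi$ and $0<i<n$.

A frame involves no Galois action, but one can be recovered by approximation.

\begin{lemma}\label{approx}
Let $S$ be a frame over $\cA$, and let $g'_\sigma\in\GL_n(\overline\cK\otimes_\sigma\cA)$ be sufficiently close to $g_\sigma$ modulo $t^h$. Then an open subgroup of $G_\cK$ has a continuous representation over $\cA$ whose specializations are semistable, with filtered modules given by $(\Phi,N,g',\mu)$.
\end{lemma}

\begin{proof}
Put
$$H=\{s\in B_{\log,\cA}^n:\varphi s=\Phi s,\ \partial s=Ns\},\qquad Q=\textstyle\prod_\sigma(B^+_{\mathrm{dR},\cA})^n/t^{\mu_\sigma}.$$
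Multiplication by $S^{-1}$ identifies $H$ with the set of $y\in B_{e,\cA}^n$ such that each $\iota_\sigma(Sy)$ is integral. So by~(\ref{fund}), the map $s\mapsto(g_\sigma^{-1}\iota_\sigma s)_\sigma$ is a split surjection $H\to Q$ of Banach $\cA$-modules. Its kernel is free on the columns of $S$.

The nearby map defined by $g'$ is then also split surjective, and its kernel has a basis $S'$ close to $S$. This map commutes with an open subgroup of $G_\cK$, which therefore acts continuously on the kernel. The element $\det(S^{-1}S')\in B_{e,\cA}$ has no poles, so it lies in $\cA$. It is close to $1$, so it is a unit. Hence $S'$ is a frame with matrices $g'_\sigma$, and at each point it is a period matrix for the kernel. (Periods in $B_{\log}[1/t]$ compute $D_{\mathrm{st}}$; see \cite[Chapter~10]{FF}.)
\end{proof}

Such $g'$ exist because $\overline\cK$ is dense in $\BdR$~\cite{Col}. By interpolation, we may also prescribe $g'$ at two points of $\mathrm{Sp}\,\cA$, as any algebraic matrices sufficiently close to the values of $g$.

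\subsection{Changing the Frobenius}
Write each $(\Phi_i,N)$ as a sum of Jordan blocks for $N$, with $\Phi_i$ diagonal. Let $T$ be the identity component of the group of determinant one matrices which are scalar on each block. After an unramified twist of $\rho_1$ (made before choosing $L$), we have $\Phi_1\in\Phi_0T$.

The inequalities~(\ref{deep}) define a convex polytope of valuations, and so a connected smooth affinoid in $\Phi_0T$. Removing the locus of repeated eigenvalues keeps it connected. Thus $\Phi_0$ and $\Phi_1$ lie in a connected smooth affinoid $\mathrm{Sp}\,\cA$ on which~(\ref{deep}) holds and the eigenvalues are distinct. We construct a frame over $\cA$, by a matrix version of the Weierstrass products of~\cite{FF}.

Write the characteristic polynomial of $\Phi$ as $Z^n-\sum_ix_i\varpi^{d_1+\dots+d_i}Z^{n-i}$. Then $x_n$ is a constant unit, and $|x_i|\le|\varpi|$ for $i<n$. Let $u$ be the matrix with first row $(x_1,\dots,x_n)$, ones on the subdiagonal, and zeros elsewhere. Over $\cA$, the matrix $\Phi$ is conjugate to $\Phi'=u\,\mathrm{diag}(\varpi^{d_i})$. For the moment we treat the $x_i/\varpi$ with $i<n$ as coordinates on a unit polydisc.

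Choose $a_\sigma\in\m_{C^\flat}$ such that $\iota_\sigma(\varpi-[a_\sigma])$ is a uniformizer, and put
$$\Psi=u\,\mathrm{diag}\Big(\prod\nolimits_\sigma(\varpi-[a_\sigma])^{\mu_{\sigma,i}}\Big).$$
Modulo $\varpi$, this is a constant matrix $\bar\Psi$. The map $w\mapsto\varphi w-\bar\Psi w$ of affine $n$-space over $\OL_{C^\flat}$ is finite flat and generically \'etale. So it is surjective on integral points, and its kernel spans $(C^\flat)^n$. Successive approximation modulo powers of $\varpi$ gives a matrix $Y$ over $A_{\inf}\langle x_i/\varpi\rangle$ with $\varphi Y=\Psi Y$, whose reduction is constant with nonzero determinant.

The matrix $\Psi-\Phi'$ is divisible by some $[a]$ with $|a|<1$. So
$$U=\lim_k\,\Phi'^{-k}\varphi^{k-1}(\Psi)\cdots\varphi(\Psi)\Psi$$
converges over $B$, and $\varphi(U)\Psi=\Phi'U$. Thus $S=UY$ satisfies $\varphi S=\Phi'S$.

The function $\det U$ vanishes to order $\sum_i\mu_{\sigma,i}$ at $\iota_\sigma$, and these orders add up to the degree $v_L(\det\Phi')$. So $\det S$ is a function on the polydisc times a fixed section with exactly these zeros. The function is a unit, because $\det Y$ is nonzero at every point. Hence $S$ is invertible once $t$ is. Also, in the product $S=\Phi'^{-1}\varphi(U)\Psi Y$, every factor other than $\Psi$ is invertible at $\iota_\sigma$. Pull $S$ back to $\cA$, undo the conjugation, and multiply on the left by $\exp(N\log[p^\flat])$. The result is a frame.

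Apply Lemma~\ref{approx}, taking $g'$ generic at $\Phi_0$ and $\Phi_1$. We find that some generic representation with Frobenius $\Phi_0$ is linked to some generic representation with Frobenius $\Phi_1$. So we may assume that $\Phi_0=\Phi_1=\Phi$.

\subsection{Changing the filtration}
Let $\cE$ be the bundle on $X$ whose sections are the solutions of $\varphi s=\Phi s$, $\partial s=Ns$. For algebraic $g$ and nondecreasing weights $\nu$, let $\cE(g,\nu)\subset\cE$ be the modification with lattice $g_\sigma t^{\nu_\sigma}$ at $y_\sigma$. Its Harder--Narasimhan filtration comes from sub-$(\varphi,N)$-modules \cite[Chapter~10]{FF}, and these are sums of eigenlines. For generic $g$, a sum of $i$ eigenlines with product of eigenvalues $\alpha$ gives a subbundle of degree
$$v_L(\alpha)-\sum\nolimits_\sigma(\nu_{\sigma,n-i+1}+\dots+\nu_{\sigma,n}).$$

Let $\mu'$ be obtained from $\mu$ by lowering each $\mu_{\sigma,n}$ by one. By~(\ref{deep}), $\cE(g,\mu)$ is semistable of slope $0$ and $\cE(g,\mu')$ is semistable of slope $e/n>h$. In particular, every generic $g$ defines a semistable representation. We may therefore change one flag at a time, and assume that $\rho_0$ and $\rho_1$ differ only at one embedding $\sigma_0$.

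Rescale a column so that the two matrices at $\sigma_0$ have the same determinant. Using elementary matrices, join them by $g_{\sigma_0}(x)\in\GL_n(\overline\cK[x])$, with $x=0$ and $x=1$ giving the two ends. We get a bundle $\cF=\cE(g(x),\mu')$ on $X\times\A^1$. It contains the pullback of $\cF_0(-hy_{\sigma_0})$, which has positive slope, and the quotient has affine support. So $H^1(\cF)=0$.

The period matrix $S_i$ of $\rho_i$ is a map $\OL_X^n\to\cF_i$. It has corank one at each $y_\sigma$ and is invertible elsewhere. In a general basis of $\rho_i$, its first $n-1$ columns are independent at every point. Since $H^1(\cF)=0$, there are sections $s_1,\dots,s_{n-1}$ of $\cF$ which restrict to these columns at $x=0$ and at $x=1$. Put
$$\omega=s_1\wedge\dots\wedge s_{n-1}\wedge{-}:\cF\to\det\cF.$$
Its zero locus $Z$ misses $x=0$ and $x=1$.

Suppose that a component of $Z$ dominates $X$. It is defined by a polynomial in $x$ over $L(X)$ with constant term $1$. Since it misses $x=0$, the coefficients have no poles, so they lie in $L$. Every other component of $Z$ is a point $(y,a)$ with $a\in C_y$. Next, the value of $\omega$ on the last column of $g_\sigma(x)t^{\mu'_\sigma}$, taken modulo $t$, is a polynomial $\lambda_\sigma\in C[x]$. It does not vanish at $0$ or $1$.

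Thus $Z$ and the zeros of the $\lambda_\sigma$ involve finitely many values $a\ne0,1$ of $x$, each in some $C_y$. \emph{These values cannot separate $0$ from $1$.} Indeed, $C_y$ has the same value group and residue field as $\overline L$, so there is $a'\in\overline L$ with $|a-a'|<\min(|a|,|a-1|)$. For each $a$ with $|a|\le1$, remove from the closed unit disc the open discs of radius $\min(|a|,|a-1|)$ about $a'$ and its conjugates. What remains is a geometrically connected affinoid $\mathrm{Sp}\,\cA$ which contains $0$ and $1$ and avoids every $a$.

Use $S_0$ to trivialize $\cE$ over $B_e$. The coordinates of $\omega$ generate an ideal of $B_e[x]$. By the description of $Z$, this ideal contains some $\theta f$, where $0\ne\theta\in B_e$ and $f\in L[x]$ is a unit in $\cA$. The coordinates also generate the unit ideal of $(B_e/\theta)_\cA$, since they have no common zero there. So they generate the unit ideal of $B_{e,\cA}$. Hence there is a section $s_n$ over $B_{e,\cA}$ with $\omega(s_n)=\det S_0$.

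At each $y_\sigma$, the sections $s_1,\dots,s_{n-1}$ are part of a basis of $\cF_\cA$, because $\lambda_\sigma$ is a unit. The last coordinate of $s_n$ in this basis is $t$ times a unit. By~(\ref{fund}), we can make its other coordinates integral by subtracting a $B_{e,\cA}$-combination of $s_1,\dots,s_{n-1}$. Then $S=(s_1,\dots,s_n)$ spans the kernel of $\omega\bmod t$ at $y_\sigma$.

This kernel is the lattice $g_\sigma t^{\mu'_\sigma}v_\sigma\,\mathrm{diag}(1,\dots,1,t)$, where $v_\sigma$ is lower unipotent and can be taken equal to $1$ at $x=0,1$. As $\mu'_\sigma$ is nondecreasing, $t^{\mu'_\sigma}v_\sigma t^{-\mu'_\sigma}$ is integral. So $S$ is a frame whose matrices $g$ specialize to those of $\rho_0$ and $\rho_1$. By Lemma~\ref{approx}, the two representations are linked. \qed

\section{Global Families}\label{global}

We prove Theorem~\ref{globthm}. Let $n=\dim R_i$.

\subsection{A family modulo $p^M$}

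\begin{lemma}\label{lattice}
After conjugation, $R_0$ and $R_1$ take values in $\cG_n(\overline\Z_p)$ and have equal reductions. In case {\rm(b)}, the lattice for $R_1$ can be taken to be the sum of a lattice in $V$ and its dual.
\end{lemma}

\begin{proof}
Take a $G_K$-stable $\overline\Z_p$-lattice with semisimple reduction. Its dual has the same property. Write the two as $\bigoplus\overline\Z_pe_i$ and $\bigoplus a_i\overline\Z_pe_i$. Their midpoint $\bigoplus a_i^{1/2}\overline\Z_pe_i$ is self-dual. The absolute value of a matrix entry for the midpoint is the geometric mean of those for the two lattices. So the midpoint is stable, and the radical of the image of the integral group ring kills its reduction. The reduction is therefore semisimple.

The reduced pairing is a sum of hyperbolic pairings and of pairings on the conjugate self-dual isotypic parts. Each of the latter is given by a form on a multiplicity space, whose sign is determined by the constituent. Such a form is unique up to isomorphism, unless $p=2$ and the dimension is even. In that case, a non-alternating form is the sum of an alternating form and $\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$. Rescale lifts of the last two copies of the constituent by $a$ and $a^{-1}$, with $|a|<1$ close to $1$. This keeps the reduced representation and makes the form alternating. The two reductions are now isometric. A sum of a lattice and its dual needs no rescaling.
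\end{proof}

Choose a large coefficient field $L$, with integers $\OL$ and uniformizer $\varpi$, so that $R_0\equiv R_1\bmod\varpi^2$. We define an $\OL[z]$-algebra $\cB$ with an involution $*$, and a cocycle $\kappa$.
\begin{itemize}
\item In case (a), let $\cB=M_n(\OL[z])$, let $*$ be the transpose, and let $\kappa=0$.
\item In case (b), let $\cB\subset M_n(\OL[z])$ consist of the matrices whose two off-diagonal blocks are divisible by $z$, and let $*$ be the adjoint for the hyperbolic form. Let $\kappa=\kappa^++\kappa^-$, where the cocycles $\kappa^\pm$ are divisible by $\varpi$ and represent nonzero classes in $H^1_f(F,\n^\pm)$.
\end{itemize}
In both cases $\cB$ has an $\OL[z]$-basis which $*$ permutes. For an $\OL[z]$-algebra $A$, put $\cB_A=\cB\otimes A$ and $\cG(A)=\cB_A^\times\rtimes\{1,j\}$, with $jgj=(g^*)^{-1}$. There is a natural map $\cG(A)\to\cG_n(A)$.

The representation $R_0$ gives a homomorphism from $G_F$ to the fibre of $\cG$ at $z=\varpi$. Likewise $(1+z\kappa)R_1$ gives a homomorphism to the fibre at $z=0$. Their coordinates are congruent modulo $\varpi$.

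\emph{In both fibres, the image of $G_{K_\infty}$ spans $\cB[1/p]$.} This needs proof only in case~(b) at $z=0$. There the span maps onto the block diagonal quotient. The radical is the sum of two non-isomorphic simple bimodules. If the span missed one of them, then $\kappa^+$ or $\kappa^-$ would vanish in the cohomology of $G_{K_\infty}$. Inflation-restriction excludes this, since $\n^\pm$ has no $G_{K_\infty}$-invariants.

Let $S$ be a finite set of finite places containing those above $p$, those where $K$, $\psi$, $R_0$ or $R_1$ ramifies, and one more. For $v\in S$, take a component of some $\cX_N$ which links $R_0$ and $R_1$ on an open subgroup $D_v$ of a decomposition group. The product of these components and the disc $|z|\le|\varpi|$ is smooth and connected. It contains the points $x_0=(R_0,\varpi)$ and $x_1=(R_1,0)$.

In case~(b), blow up $x_1$, pass to the chart where $z$ generates the exceptional ideal, and replace $x_1$ by the point given by the tangent vector $(\kappa,\partial/\partial z)$. In either case, the universal local representations take values in $\cB^\times$ and specialize at $x_0$ and $x_1$ to the two homomorphisms above. A Zariski open Stein subspace containing both points is connected and is an increasing union of affinoids. So both points lie in a connected smooth affinoid $\mathrm{Sp}\,\cA$.

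Shrink each $D_v$ so that the family $\varrho_v:D_v\to\cB_\cA^\times$ is trivial modulo $\varpi^2\cA^\circ$. Let $A\subset\cA^\circ$ be the ring of power series over $\OL$ in $z$ and the coordinates of the $(\varrho_v(\gamma)-1)/\varpi$, where $\gamma$ runs over finite sets of topological generators of the $D_v$. Then $A$ is a complete Noetherian local domain with finite residue field. Each $\varrho_v$ takes values in $1+\varpi\cB_A$. Modulo any power of $p$, its image is generated by finitely many elements of a nilpotent torsion group, so it is finite. Let $I$ be the kernel of $(x_0,x_1):A\to\OL\times\OL$.

Let $\Gamma$ be the image of $G_F$ in $\cG(A/I)\times\Z_p^\times$, the second component being $\eps$. Each element of $\Gamma$ lifts to $\cG(A)\times\Z_p^\times$, by interpolating its coordinates linearly in $z$. Complex conjugations lift to involutions, because the condition $g^*=g$ is linear. Let $\Theta$ be the closed subgroup generated by:
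\begin{itemize}
\item the lifts of a finite set which topologically generates $\Gamma$, contains a complex conjugation at each real place, and contains elements of $G_{K_\infty}$ spanning both fibres;
\item the elements $(1+\varpi z(z-\varpi)\beta,1)$, with $\beta$ in the basis of $\cB$.
\end{itemize}
The listed elements of $\Theta\cap(\cB_A^\times\times1)$, together with $1$, span $\cB[1/p]$ over $L[z]$. So there is $\nu$ such that their $A$-span contains $p^\nu\cB_A$. Increase $\nu$ so that $\eps|_{G_K}\not\equiv1\bmod p^{\nu+1}$. Put $C=5\nu$ and $M=2C+1$.

\begin{lemma}\label{embed}
After an extension, linearly disjoint from any given finite extension, there is a continuous $R:G_{F,S}\to\cG(A/p^MI)$ lifting the given homomorphism to $\cG(A/I)$, such that:
\begin{enumerate}
\item the $A$-span of $R(G_{K_\infty})$ contains $p^\nu\cB_{A/p^MI}$, and $\eps|_{G_K}\not\equiv1\bmod p^{\nu+1}$;
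\item each $v\in S$ splits in $K$, and $R|_{G_{F_v}}$ lifts to a restriction of a conjugate of one of the local families, again denoted $\varrho_v$;
\item {\rm(A2)} applies, $\psi$ is crystalline above $p$, and $R_0$ is automorphic.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Theta_M$ be the image of $\Theta$ in $\cG(A/p^MI)\times\Z_p^\times$. As with the $\varrho_v$, the image of $\Theta$ in $\cG(A/p^M)$ is finite. Since $p^MI=p^MA\cap I$, the map $\Theta_M\to\Gamma$ has finite kernel. So $\Theta_M=\Gamma\times_{\Gal(F_1/F)}H$ for a finite Galois extension $F_1/F$ and a finite group $H$ surjecting onto $\Gal(F_1/F)$.

Let $Y$ be the open subset of a faithful linear representation of $H$ on which $H$ acts freely, and put $T=Y_{F_1}/H$. This is a smooth geometrically connected $F$-variety, and $\pi_1(T)$ surjects onto $\Theta_M$. Complex conjugations lift to involutions, so $T$ has points at all real places by Hilbert~90. By (A5), we get a surjection $G_{F'}\to\Theta_M$ lifting the map to $\Gamma$. This gives $R$ and~(1).

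Surjectivity survives any further extension which is linearly disjoint from a certain finite one. Make such an extension with large completions at finitely many places \cite[Lemma~4.1.2]{CHT}. We can arrange that $R\bmod p^M$ is unramified outside $S$, and that both it and the $\varrho_v\bmod p^M$ are trivial locally at $S$. Conjugate the local families by suitable elements of $\Theta$. They then agree with $R$ modulo $I$ and modulo $p^M$, which gives~(2). The first two assertions of~(3) are arranged in the same way, and the last follows from (A3).
\end{proof}

From now on $F$ is fixed.

\subsection{Taylor--Wiles primes}
Put $\g=\cB_A\otimes_AI/p^{C+1}I$, with the adjoint action of $G_{F,S}$. This action has finite image. The Pontryagin dual $\g^\vee$ is a bimodule over $\bar\cB=\cB_A/p^{C+1}$.

\begin{lemma}\label{kill}
Let $y\in H^1(G_{F,S},\g^\vee(1))$. If $\langle y(\gamma),R(\gamma)\otimes a\rangle=0$ for all $\gamma\in G_{K_\infty}$ and $a\in I$, then $p^Cy=0$.
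\end{lemma}

\begin{proof}
The rule $\partial\gamma=y(\gamma)R(\gamma)$ defines a derivation $A[G_{K_\infty}]\to\g^\vee$, and $\langle\partial x,1\otimes a\rangle=0$ for all $x$. If $R(x)=0$ in $\bar\cB$, then
$$\langle\partial x,R(\gamma)\otimes a\rangle=\langle\partial(x\gamma),1\otimes a\rangle=0,$$
so $p^\nu\partial x=0$. Thus $p^\nu\partial$ descends to the image of the group algebra, which contains $p^\nu\bar\cB$.

Choose $g\in G_K$ with $\eps(g)\not\equiv1\bmod p^{\nu+1}$. Put $h=R(g)$ and $\gamma'=g\gamma g^{-1}$. Apply the descended derivation to the identity $R(\gamma')\cdot p^\nu h=p^\nu h\cdot R(\gamma)$. We find that
$$\gamma'\mapsto p^{2\nu}\left(y(\gamma')-hy(\gamma)h^{-1}\right)$$
is a coboundary on $G_{K_\infty}$. So is $\gamma'\mapsto y(\gamma')-\eps(g)hy(\gamma)h^{-1}$, because $y$ is defined on $G_K$. Hence $p^{3\nu}y$ is inflated from the abelian group $\Gal(K_\infty/F)$, with values in the $G_{K_\infty}$-invariants.

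These invariants commute with $p^\nu h$, so $p^\nu(g-\eps(g))$ kills them. Since $g-1$ kills the cohomology of the abelian group, so does $p^{2\nu}$.
\end{proof}

The module $\g^\vee(1)$ has finite exponent, and $G_{F,S}$ acts on it through a finite quotient. By class field theory, all its cocycles factor through a single finite quotient $\bar G$ of $G_{F,S}$. Choose $\gamma_1,\dots,\gamma_q\in G_{K_\infty}$ which represent the whole image of $G_{K_\infty}$ in $\bar G$, and such that each $R_0(\gamma_i)$ has distinct eigenvalues.

For each $N\ge M$, choose a set $Q_N=\{v_1,\dots,v_q\}$ of places outside $S$, split in $K$ and of norm $1\bmod p^{2N}$. We require a Frobenius lift $\phi_i$ at $v_i$ to agree with $\gamma_i$ in $\bar G$ and under $R_0\bmod p^N$. Let $\sigma_i$ generate tame inertia at $v_i$.

\begin{lemma}\label{newton}
There is $R^{(N)}:G_{F,S\cup Q_N}\to\cG(A/p^NI)$, congruent to $R$ modulo $I$ and conjugate to $\varrho_v$ at each $v\in S$, such that
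\begin{equation}\label{tw}
R^{(N)}(\sigma_i)=1+u_iR^{(N)}(\phi_i)\qquad\text{for some }u_i\in I.
\end{equation}
\end{lemma}

\begin{proof}
Let $H^2_c(\g)$ be the cohomology of $G_{F,S\cup Q_N}$ with compact supports at $S$, $Q_N$ and infinity. Let $\mathcal L_i\subset H^1(F_{v_i},\g)$ be generated by the unramified classes and the cocycles $\phi_i\mapsto0$, $\sigma_i\mapsto R(\phi_i)\otimes a$. By Poitou--Tate duality, the cokernel of $\bigoplus\mathcal L_i\to H^2_c(\g)$ is dual to the group of $y\in H^1(G_{F,S},\g^\vee(1))$ such that $\langle y(\phi_i),R(\phi_i)\otimes a\rangle=0$ for all $i$ and $a$. By Lemma~\ref{kill}, this cokernel is killed by $p^C$.

Put $J_k=p^kI$. Suppose that $M\le k<N$ and that we have a solution modulo $J_k$ which is congruent to $R$ modulo $J_{C+1}$, with $u_i\in J_{C+1}$. For $k=M$, take $R$ itself. Lift the local restrictions to $A/J_{k+C+1}$, keeping their required shapes. At $v_i$, we lift $u_i$ and the image of $\phi_i$ freely; the tame relation holds by the congruence on the norm. At real places, we lift an element fixed by $*$. There is an obstruction $o\in H^2_c(\g)$ to finding a global lift with these restrictions, up to conjugacy.

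Consider the map from the square-zero extension $A/J_{k+C+1}\to A/J_k$ to the square-zero extension $A/J_{k+1}\to A/J_{k-C}$. Both kernels are isomorphic to $I/p^{C+1}I$, and the induced map is multiplication by $p^C$. So the obstruction for the second extension is $p^Co$, and it comes from $\bigoplus\mathcal L_i$.

Changing a local lift by $\mathcal L_i$ preserves~(\ref{tw}), because $u_i\g=0$. After such a change the obstruction vanishes. We get a solution modulo $J_{k+1}$ which agrees with the old one modulo $J_{k-C}\subset J_{C+1}$.
\end{proof}

Let $F_1$ now be the field cut out by $R\bmod\m_A$. Let $\Gamma_N$ be the Galois group over $F$ of the maximal pro-$p$ extension of $F_1$ unramified outside $S\cup Q_N$, and define $\Gamma_0$ using $Q_0=\emptyset$. The kernel of $\Gamma_N\to\Gamma_0$ is normally generated by the $\sigma_i$, so $\Gamma_N$ has a bounded number of generators. Let $\Gamma_{N,k}$ be the quotient of $\Gamma_N$ by the $k$th iterated Frattini subgroup of the image of $G_{F_1}$. Its order is bounded independently of $N$.

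Fix a nonprincipal ultrafilter $\mathcal U$ on the set of $N$, and put $\Gamma_\infty=\varprojlim_k\prod_{\mathcal U}\Gamma_{N,k}$. This profinite group receives maps from $G_{F_v}$ for $v\in S$. It contains commuting pairs $\phi_i,\sigma_i$, and its quotient by the $\sigma_i$ is $\Gamma_0$. Write $\Gamma_{\infty,K}$ for its index two subgroup fixing $K$.

Since $A$ is compact, the $R^{(N)}$ have a limit
$$R_A:\Gamma_\infty\to\cG(A)\to\cG_n(A).$$
It specializes to $R_i$ at $x_i$, it is conjugate to $\varrho_v$ at $v\in S$, and it satisfies~(\ref{tw}) for some $u_i\in I$. Moreover $R_0(\phi_i)=R_0(\gamma_i)$. The $u_i$ make $A$ an algebra over $\Lambda=\OL[[u_1,\dots,u_q]]$.

\subsection{A finite patched module}
Choose a level for $G$ which is hyperspecial outside $S$ and Iwahori above $p$. At the other places of $S$, make it small enough that $R_0$ occurs and all arithmetic stabilizers are trivial. Let $M_0$ be the module of $\OL$-valued automorphic forms of this level and of the weight of $R_0$, localized at the maximal ideal given by $R_0$. Define $M_N$ in the same way, with pro-unipotent Iwahori level at $Q_N$.

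The module $M_N$ is projective over $\OL[\Delta_N]$, where $\Delta_N=\prod_i(k(v_i)^\times)^n$. Summing over $\Delta_N$ identifies its coinvariants with the forms of Iwahori level. By (A2), its spherical Hecke algebra $\T_N$ carries an $n$-dimensional determinant of $\Gamma_{N,K}$ in the sense of~\cite{Che}. Call its trace $T_N$.

The Hecke algebra at $v_i$ has a basis $T_w$ indexed by monomial matrices modulo principal units; see~\cite{Vig}. It contains commuting Bernstein elements $X_{i,a}$ and $Y_{i,a}$, for $1\le a\le n$. They are attached to the images of $\phi_i$ and $\sigma_i$ in $F_{v_i}^\times$, placed in the $a$th diagonal position. The $Y_{i,a}$ generate $\Delta_N$. Normalize the $X_{i,a}$ by powers of the norm of $v_i$ and by $\psi^{n-1}(\phi_i)$, to match $R_\Pi$. Symmetric polynomials in these elements are central, and local-global compatibility gives
\begin{equation}\label{lg}
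T_N(\phi_i^k\sigma_i^l)=\sum\nolimits_aX_{i,a}^kY_{i,a}^l\qquad\text{on }M_N.
\end{equation}
Put $\Lambda_k=\Lambda/\m_\Lambda^k$. For $N\ge k$, define
$$M_{N,k}=(M_N\otimes_\OL\Lambda_k)/(Y_{i,a}-1-u_iX_{i,a})_{i,a}.$$

\begin{lemma}\label{weyl}
The module $M_{N,k}$ is free over $\Lambda_k$. It has an action of $W=(S_n)^q$ which commutes with $\Lambda$ and $\T_N$. On $M_{N,k}/(u)$, the element $e=\sum_{w\in W}w$ is a Hecke-equivariant surjection onto $M_0/\varpi^k$ followed by an $\OL$-split injection.
\end{lemma}

\begin{proof}
We have $(1+u_iX_{i,a})^{p^k}=1$ over $\Lambda_k$. So the operators $Y_{i,a}(1+u_iX_{i,a})^{-1}$ define a second action of $\Delta_N$ on the free module $M_N\otimes\Lambda_k$. It agrees with the first modulo $\m_\Lambda$, so the module is projective over $\Lambda_k[\Delta_N]$ for this action too. Its coinvariants $M_{N,k}$ are therefore free.

The defining relations imply that $Y_{i,a}^{p^k}=1$. Impose only these weaker relations at first; they are stable under the Hecke algebra. For a simple reflection $s$ with coroot $\alpha^\vee$, we have
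$$T_s^2=\#k(v_i)+T_{s'}\sum\nolimits_{x\in k(v_i)^\times}T_{\alpha^\vee(x)},$$
where $s'$ is $s$ times a diagonal matrix of signs. In our quotient $\#k(v_i)=1$. The sum vanishes, since each of its values is repeated a multiple of $p^k$ times. So $T_s^2=1$, and by the braid relations $w\mapsto T_w$ is a group homomorphism. Thus $W$ acts, and it permutes the pairs $(X_{i,a},Y_{i,a})$ for each $i$. The action descends to $M_{N,k}$.

Finally, $M_{N,k}/(u)$ is the module of forms of Iwahori level modulo $\varpi^k$. On it, $e$ is the trace to hyperspecial level followed by the inclusion. The first map is surjective and the second is split, because stabilizers are trivial.
\end{proof}

Let $M_\infty=\varprojlim_k\prod_{\mathcal U}M_{N,k}$. Each ultraproduct is flat over $\Lambda_k$, hence free. So $M_\infty$ is the completion of a free $\Lambda$-module, possibly of infinite rank. \emph{We claim that $P=eM_\infty$ is finitely generated.}

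Let $\widehat\Lambda=L[[u]]$ and $\widehat M=\varprojlim_l(M_\infty/(u)^l)[1/p]$, so that $M_\infty\subset\widehat M$. As $e/|W|$ is an idempotent, Lemma~\ref{weyl} shows that $\widehat P=e\widehat M$ is free over $\widehat\Lambda$, with $\widehat P/(u)=M_0[1/p]$. Let $d$ be its rank. Choose a $\Lambda$-linear map $M_\infty\to\Lambda^d$ whose reduction modulo $(u)$ is injective on $M_0$. It induces an isomorphism $\widehat P\simeq\widehat\Lambda^d$, so it embeds $P$ in $\Lambda^d$. This proves the claim, and shows that $P\otimes_\Lambda\widehat\Lambda=\widehat P$.

The image $P_k$ of $P$ in $\prod_{\mathcal U}M_{N,k}$ is finite. So it is identified with $eM_{N,k}$ for $\mathcal U$-almost all $N$, and $P=\varprojlim P_k$. A finitely generated profinite group has only finitely many continuous determinants lifting a given one to a given finite local ring \cite[Proposition~3.7]{Che}. So the action of $T_N$ on $P_k$ factors through some $\Gamma_{N,k'}$ with $k'$ independent of $N$. In the limit we get a continuous pseudocharacter
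$$T:\Gamma_{\infty,K}\to\T\subset\End_\Lambda(P),$$
where $\T$ is the finite $\Lambda$-algebra generated by its values. It is conjugate self-dual, and by~(\ref{lg}) it satisfies
\begin{equation}\label{trtw}
T(\phi_i^k\sigma_i)=T(\phi_i^k)+u_iT(\phi_i^{k+1}).
\end{equation}

\subsection{The proof of Theorem~\ref{globthm}}
Let $\T'$ be the local factor of $\T\otimes\widehat\Lambda$ corresponding to $R_0$. It acts on a nonzero free summand of $\widehat P$. Since $R_0$ is absolutely irreducible, $T$ is the trace of a deformation $R':\Gamma_\infty\to\cG_n(\T')$ of $R_0$. This follows from the theorem of Nyssen and Rouquier on $\Gamma_{\infty,K}$, and from Schur's lemma for the pairing.

\emph{$R'$ satisfies~(\ref{tw}).} The matrix $R'(\sigma_i)-1-u_iR'(\phi_i)$ commutes with $R'(\phi_i)$, whose characteristic polynomial has unit discriminant. So it lies in the \'etale algebra $\T'[R'(\phi_i)]$. By~(\ref{trtw}), it is in the kernel of the trace form, so it is zero.

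\emph{The Artinian quotients of $R'$ are semistable at $v|p$.} For a function $f$ on a group, let $V(f)$ be the $\OL$-span of its translates. Let $\lambda:\T'\to L$ be a linear form which factors through an Artinian quotient, scaled so that $\lambda(\T)\subset\OL$. Then $V(\lambda T)$ is finite free over $\OL$.

Modulo any power of $p$, the form $\lambda$ factors through the image of $\T$ in some $\End(P_k)$. So, as a $G_{F_v}$-module, each $V(\lambda T)/p^l$ is a quotient of some $V(T_N)$. The latter is a lattice in a semistable representation, with weights bounded independently of $N$. By Liu's theorem on limits of torsion semistable representations~\cite{Liu}, $V(\lambda T)[1/p]$ is semistable. The image of $R'$ spans $M_n(\T')$, so each Artinian quotient of $R'$ embeds in a finite sum of such representations.

Now let $\widehat A$ be the completion of $A[1/p]$ at $x_0$, and put $D=\T'\otimes_{\widehat\Lambda}\widehat A$. This is a complete local ring which acts on a nonzero free $\widehat A$-module. As $A$ is a domain, the map $A\to D$ is injective.

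\emph{$R'$ and $R_A$ are conjugate over $D$.} Suppose that they agree modulo $\m_D^k$, with $k\ge1$. Their difference modulo $\m_D^{k+1}$ is a cocycle with values in $\ad\,R_0\otimes\m_D^k/\m_D^{k+1}$. Both representations satisfy~(\ref{tw}) with the same $u_i\in\m_D$, so the cocycle vanishes on each $\sigma_i$. It is therefore a cocycle of $\Gamma_0$. It is de Rham above $p$, because both representations are semistable there. By (A4) it is a coboundary, and the claim follows by induction.

Let $\xi\in\OL[\Gamma_{\infty,K}]$, and let $f_\xi$ be the characteristic polynomial of $T(\xi)$ on $P\otimes\mathrm{Frac}\,\Lambda$. Its coefficients lie in $\Lambda$, which is normal. Modulo $(u)$, it is the characteristic polynomial on $M_0$. By the last paragraph,
$$f_\xi(\Tr\,R_A(\xi))=0$$
holds in $D$, and hence in $A$. Specialize at $x_1$, where the $u_i$ vanish. We find that $\Tr\,R_1(\xi)=\Tr\,R_\Pi(\xi)$ for one of the finitely many $\Pi$ contributing to $M_0$. A vector space over $L$ is not a finite union of proper subspaces, so a single $\Pi$ works for every $\xi$. Thus $R_1|_{G_K}\simeq R_\Pi$. \qed

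\section{Complements}\label{comp}

The spacing condition is used only to find an integer $k$ for which $\Hy(\rho\otimes\psi^{-k})$ is regular. Formula~(\ref{count}) still gives information without it. Calegari~\cite[\S5]{C1} singles out, as beyond his method, the three-dimensional representations of $G_\Q$ whose weights $a_1<a_2<a_3$ are not in arithmetic progression. For these, the three middle elements of $\Sigma$ are $a_1+a_3$ (twice) and $2a_2$. So every strongly irreducible geometric representation with these weights satisfies
$$|a_1+a_3-2a_2|\le1.$$

We cannot exclude the weights $(0,1,3)$. Nor can we prove oddness for a non-self-dual representation with weights $(0,1,2)$. In both cases, every useful twist makes $\Hy(V)$ irregular, and such representations do not occur on a definite unitary group. Irregular weights also obstruct the following question.

\begin{question}
Let $E$ be totally real, and let $\rho:G_E\to\GL_2(\Qbar_p)$ be irreducible and geometric, with distinct Hodge--Tate weights at one embedding at least. Must $\rho$ be odd?
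\end{question}

\section{$V\otimes b$ has big image}

It remains to prove the lemma used in section~\ref{tensor}.

\begin{lemma}\label{big}
Suppose that $\zeta_p\in K$. Let $V$ be a strongly irreducible regular geometric representation of $G_K$. Let $b$ be irreducible and automorphic, of dimension $m$ prime to $p$. Suppose that for some $\tau$ the weights of $b$ are $\beta_i=B(m+1)^i$, where $B$ exceeds every difference of two $\tau$-weights of $V$. Then:
\begin{enumerate}
\item $V\otimes b$ is irreducible on $G_{K_\infty}$.
\item If the Zariski closure of the image of $V$ contains $\SL(V)$, then a dense set of elements of $G_{K_\infty}$ have distinct eigenvalues on $V\otimes b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H\subset\PGL(V)\times\PGL(b)$ be the Zariski closure of the image of $G_K$, with projections $H_V$ and $H_b$. By Sen's theory, $H^0$ contains a Hodge--Tate cocharacter $\mu$ for $\tau$.

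The group $H_V^0$ is semisimple. By regularity, each of its simple factors has a root on which $\mu$ is nonzero. This value is a difference of two weights of $V$, so it is not divisible by $B$. On the roots of $H_b^0$, however, $\mu$ takes values in $B\Z$. By Goursat's lemma, $H$ contains $H_V^0\times1$.

Let $H'$ be the Zariski closure of the image of $G_{K_\infty}$. The quotient $H/H'$ is commutative and reductive, so $H'$ contains $H_V^0\times1$. A character of $H/H'$ has a power which factors through $H_b$. So it gives a Hodge--Tate character of $\Gal(K_\infty/K)$ which is pure of weight zero, and hence has finite order. Thus $H/H'$ is finite. It is a $p$-group, since $\zeta_p\in K$. As $p\nmid m$, Clifford theory shows that $b$ is irreducible on $G_{K_\infty}$. Since $H_V^0$ acts irreducibly on $V$, part~(1) follows.

For~(2), we have $H=\PGL(V)\times H_b$. The image of a nonempty open subset of $G_{K_\infty}$ is Zariski dense in at least one component of $H$. So it suffices to find, in each component of $H_b$, an element with distinct eigenvalues on $b$. We can then pair it with a general diagonal element of $\PGL(V)$.

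Each component contains an element $h$ which normalizes a maximal torus containing the image of $\mu$. This element permutes the weight lines of $b$. On a cycle $J$ of this permutation, the eigenvalues of $h\mu(x)$ are all the $|J|$th roots of a nonzero constant times $x^{\sum_{i\in J}\beta_i}$. Disjoint nonempty sets of the $\beta_i$ have different averages. So the eigenvalues are distinct for general $x$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BLGGT} T.~Barnet-Lamb, T.~Gee, D.~Geraghty, R.~Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).
\bibitem{BC} J.~Bella\"{\i}che, G.~Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).
\bibitem{TB} T.~Berger, \emph{Oddness of residually reducible Galois representations}, arXiv:1611.09315.
\bibitem{C1} F.~Calegari, \emph{Even Galois representations and the Fontaine--Mazur conjecture}, Invent. Math. 185 (2011).
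\bibitem{C2} F.~Calegari, \emph{Even Galois representations and the Fontaine--Mazur conjecture II}, J. Amer. Math. Soc. 25 (2012).
\bibitem{Car} A.~Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012); \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).
\bibitem{CL} A.~Caraiani, B.~V.~Le Hung, \emph{On the image of complex conjugation in certain Galois representations}, Compos. Math. 152 (2016).
\bibitem{Che} G.~Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, LMS Lecture Note Ser. 414 (2014).
\bibitem{Clo} L.~Clozel, \emph{Motifs et formes automorphes}, in Automorphic forms, Shimura varieties, and $L$-functions I (1990).
\bibitem{CHT} L.~Clozel, M.~Harris, R.~Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).
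\bibitem{Col} P.~Colmez, \emph{Une construction de $B_{\mathrm{dR}}^+$}, Rend. Semin. Mat. Univ. Padova 128 (2012).
\bibitem{FF} L.~Fargues, J.-M.~Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque 406 (2018).
\bibitem{FM} J.-M.~Fontaine, B.~Mazur, \emph{Geometric Galois representations}, in Elliptic curves, modular forms, and Fermat's last theorem (1995).
\bibitem{GR} B.~Gross, M.~Reeder, \emph{Arithmetic invariants of discrete Langlands parameters}, Duke Math. J. 154 (2010).
\bibitem{JS} H.~Jacquet, J.~Shalika, \emph{On Euler products and the classification of automorphic forms II}, Amer. J. Math. 103 (1981).
\bibitem{Katz} N.~Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Studies 124 (1990).
\bibitem{KLS} C.~Khare, M.~Larsen, G.~Savin, \emph{Functoriality and the inverse Galois problem}, Compos. Math. 144 (2008).
\bibitem{Kis} M.~Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).
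\bibitem{Lab} J.-P.~Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in On the stabilization of the trace formula (2011).
\bibitem{Liu} T.~Liu, \emph{Torsion $p$-adic Galois representations and a conjecture of Fontaine}, Ann. Sci. \'ENS 40 (2007).
\bibitem{NT} J.~Newton, J.~Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).
\bibitem{Pan} L.~Pan, \emph{The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. 35 (2022).
\bibitem{PT} S.~Patrikis, R.~Taylor, \emph{Automorphy and irreducibility of some $l$-adic representations}, Compos. Math. 151 (2015).
\bibitem{Qian} L.~Qian, \emph{Potential automorphy for $\GL_n$}, Invent. Math. 231 (2023).
\bibitem{Sch} P.~Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'ENS 51 (2018).
\bibitem{T1} J.~Thorne, \emph{On the vanishing of adjoint Bloch--Kato Selmer groups of irreducible automorphic Galois representations}, Pure Appl. Math. Q. 18 (2022).
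\bibitem{T2} J.~Thorne, \emph{Towards the Fontaine--Mazur conjecture for $\GL_2$}, arXiv:2608.07186.
\bibitem{Vig} M.-F.~Vign\'eras, \emph{Pro-$p$-Iwahori Hecke ring and supersingular $\overline\F_p$-representations}, Math. Ann. 331 (2005).
\end{thebibliography}
\end{document}
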